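\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ri}{{\rm i}}
\newcommand{\re}{{\rm e}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newenvironment{proof}{\noindent{\em Proof.}}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf The Gaussian threshold for time dependent Jacobi ensembles and the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how many traces of powers of a large random matrix are jointly Gaussian in total variation. Let $U$ be Haar distributed on the unitary, orthogonal or symplectic group of size $N$. The distance between $(\tr U,\dots,\tr U^m)$ and its Gaussian limit tends to $0$ if $m\le c_1N\log\log N/\log N$, and it tends to $1$ if $m\ge c_2N\log\log N/\log N$. Below the threshold the distance lies between $(N/m)^{-CN/m}$ and $(N/m)^{-cN/m}$.

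The same threshold holds for the unitary ensemble with the time dependent Jacobi weight $(1-x)^{\al}(1+x)^{\bt}\re^{-tx}$, for all $\al,\bt>-1$ and real $t$. Unless $\al^2=\bt^2=1/4$ the distance is then of order $m/N$ for $m\ge2$, and we find its leading term.
\end{abstract}

\section{Introduction}

Hankel determinants enter random matrix theory as generating functions of linear statistics. Let $x_r=\cos\theta_r$, $1\le r\le n$, have joint density proportional to
\begin{equation}\label{jac}
\prod_{r<s}(x_r-x_s)^2\prod_{r=1}^n(1-x_r)^{\al}(1+x_r)^{\bt}\re^{-tx_r},
\qquad \al,\bt>-1,\quad t\in\R,
\end{equation}
on $[-1,1]^n$, and let $D_n(t)$ be the Hankel determinant of the weight. Then $D_n(t)/D_n(0)$ is the Laplace transform of $\sum x_r$. Basor, Chen and Ehrhardt \cite{BCE} characterized it by a Painlev\'e V equation. For $\al,\bt=\pm\frac12$ they also wrote it as a Gaussian Laplace transform times a Fredholm determinant, and predicted that this determinant tends to one at a factorial rate.

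Replacing $tx$ by a polynomial of degree $m$ gives the joint generating function of the first $m$ linear statistics. For fixed $m$ these are asymptotically Gaussian; see \cite{Joh97,BC}. Our goal is to find how large $m$ can be before some test, of any kind, tells them apart from Gaussian variables.

We treat two cases together.

\medskip\noindent
{\bf Case J.} For the ensemble (\ref{jac}) put $N=2n+\al+\bt$ and
\begin{equation}\label{pk}
p_k=\sum_{r=1}^n2\cos k\theta_r+\al+(-1)^k\bt,\qquad X=\big(p_k/\sqrt k\,\big)_{k=1}^m .
\end{equation}
Let $G$ be Gaussian with identity covariance and mean $(-t/2,0,\dots,0)$.

\medskip\noindent
{\bf Case U.} Let $U$ be Haar distributed on $U(N)$, with eigenvalues $\re^{\ri\theta_r}$. Let $X\in\R^{2m}$ list the real and imaginary parts of $\sqrt{2/k}\,\tr U^k$, $1\le k\le m$, and let $G$ be standard Gaussian. Here we set $t=0$.

\medskip
Case J with $t=0$ and $\al,\bt=\pm\frac12$ describes $Sp(2n)$ and the components of the orthogonal groups. Then $p_k$ is the centered trace of $U^k$, and $N$ differs from the matrix size by one. We call these four cases and Case U the {\em group cases}. Throughout,
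$$
\Delta(N,m)=\sup_B\big|\mathbb P(X\in B)-\mathbb P(G\in B)\big|,\qquad \la=N/m,
$$
where $B$ runs over Borel sets. The distance $\Delta$ is nondecreasing in $m$.

We will show that there are constants $0<c_1<c_2$ such that, as $N\to\infty$,
\begin{equation}\label{main}
\Delta(N,m)\longrightarrow
\begin{cases}
0&\text{if }\ m\le c_1\,N\log\log N/\log N,\\
1&\text{if }\ m\ge c_2\,N\log\log N/\log N.
\end{cases}
\end{equation}
In the first range we also find the size of $\Delta$. In the group cases
\begin{equation}\label{rate}
\la^{-C\la}\le\Delta(N,m)\le\la^{-c\la}.
\end{equation}
In Case J, with $\kappa_k=\al^2-\frac14+(-1)^k(\bt^2-\frac14)$,
\begin{equation}\label{gen}
\Delta(N,m)=\frac1{\sqrt{2\pi}\,N}\Big(\sum_{k=1}^mk\kappa_k^2\Big)^{1/2}+O\big(\la^{-2}\sqrt{\log 2m}\,\big).
\end{equation}
So for $m\ge2$ the four pairs of exponents singled out in \cite{BCE} are the only ones with fast convergence.

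Here is a short account of what was known. Diaconis and Shahshahani \cite{DS} found that joint moments of the traces are exactly Gaussian once $N$ is large enough; see also \cite{DE}. Diaconis conjectured that the convergence is therefore extremely fast. Stein \cite{Stein} obtained every power of $1/N$ for the trace of an orthogonal matrix. Johansson \cite{Joh97} proved the conjecture for a single polynomial statistic, and precise results for a single trace are in \cite{CJL}. Growing $m$ was treated in the Wasserstein distance by D\"obler and Stolz \cite{DoSt}.

The closest results are those of Johansson and Lambert \cite{JL} and of Courteaut and Johansson \cite{CJ}. For $U(N)$ the first paper gives a super-exponential bound in total variation when $m\ll N^{1/2}$, and a normal approximation without a fast rate when $m\ll N^{2/3}$. For the orthogonal and symplectic groups the second bounds the total variation up to $m$ of order $N^{1/3}$. We know of no earlier result beyond these ranges. On $U(N)$, every joint moment of $X$ of bounded order is eventually exactly Gaussian if $m=o(N)$. One might expect this to be the right condition, and (\ref{main}) shows that it is not.

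The total variation bounds of \cite{JL,CJ} invert a Fourier transform, which has to be controlled far from the origin in high dimension. We use integration by parts instead. Its use for linear statistics goes back to \cite{Joh98}, and it was combined with Stein's method in \cite{Ful,DoSt,LLW,AHMP}. Iterating such an argument to gain powers of $1/N$ is the idea of \cite{Stein}, and writing the resulting equations with creation and annihilation operators is familiar from collective field theory \cite{JS}. The new step is the construction of polynomial vector fields on the eigenvalues which reproduce the Gaussian integration by parts formula for $X$ with error $\la^{-c\la}$.

Section 2 records the integration by parts formula. In section 3 we rewrite it with ladder operators and compare moments with Gaussian ones. The vector fields are built in section 4, and section 5 deduces the upper bounds. In section 6 the Fredholm determinant identities supply the lower bounds. The results are collected in Theorem \ref{thmain}.

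The letters $c,C$ denote positive constants which depend only on $\al,\bt,t$ and may change from line to line. We always assume that $\la$, and hence $N$, exceeds a large constant of this kind.

\section{Preliminaries: Notations and integration by parts}

The formulas of this section are the standard loop equations. We derive them because their exact constants matter. Write $\E$ for expectation in the ensemble and $\E_0$ for expectation when $t=0$.

In Case J let $\phi_k=2\cos k\theta$, $k\ge1$, on $\Omega=[0,\pi]$. In Case U let $\phi_i$ run over the functions $\sqrt2\cos k\theta$ and $\sqrt2\sin k\theta$, $k\ge1$, on $\Omega=[0,2\pi]$, and put $p_i=\sum_r\phi_i(\theta_r)$ and $\kappa_i=0$. In both cases $|i|$ denotes the frequency $k$ of $\phi_i$. Thus at most two indices share a frequency, and
$$
X=\big(p_i/\sqrt{|i|}\,\big)_{|i|\le m}\in\R^d,\qquad d\le 2m .
$$
Put $\psi_i=\phi_i'/|i|$. Each of the systems $\{\phi_i\}$, $\{\psi_i\}$ is orthonormal for $d\theta/2\pi$ on $\Omega$. Define
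$$
g_{ijl}=\frac1{2\pi}\int_\Omega\psi_i\phi_j\psi_l\,d\theta .
$$
Then $|g_{ijl}|\le1$, and $g_{ijl}=0$ unless one of the three frequencies is the sum of the other two. In particular, once two indices are fixed, at most four values of the third contribute.

The function $\phi_j+\ri\psi_j$ is a constant multiple of $\re^{-\ri|j|\theta}$. Hence $\phi_j\psi_l+\psi_j\phi_l$ contains only the frequency $|j|+|l|$, and
\begin{equation}\label{anti}
g_{ijl}=-g_{ilj}\qquad\text{unless }\ |j|+|l|=|i| .
\end{equation}

Consider the vector fields $V_i=\sum_r\psi_i(\theta_r)\,\partial/\partial\theta_r$. Expanding $\psi_i\psi_l$ in terms of $1$ and the $\phi_j$ gives
\begin{equation}\label{Vp}
V_ip_l=|l|\sum_r(\psi_i\psi_l)(\theta_r)=|l|\Big(N\delta_{il}+\sum_jg_{ijl}\,p_j\Big).
\end{equation}
In Case J we have added to the middle sum the terms $\frac\al2(\psi_i\psi_l)(0)+\frac\bt2(\psi_i\psi_l)(\pi)$, which vanish.

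Let $\rho$ be the density of the angles at $t=0$ and put $u_i=-\rho^{-1}\sum_r\partial_{\theta_r}(\psi_i(\theta_r)\rho)$. Then $\E_0[V_iF]=\E_0[u_iF]$ for every smooth function $F$ of the eigenvalues. There are no boundary terms in Case J, since $\psi_i(\theta_r)\rho$ vanishes at $\theta_r=0,\pi$.

To compute $u_i$, take real masses $w_x$ at finitely many angles $x$. Put $\hat w_k=\sum w_x\re^{\ri kx}$ and
$$
\mathcal L(\psi)=\sum_xw_x^2\psi'(x)+\sum_{x\ne y}w_xw_y\,\psi(x)\cot\frac{x-y}2 .
$$
Symmetrizing, and using $\cot\frac{x-y}2=\ri(\re^{\ri x}+\re^{\ri y})/(\re^{\ri x}-\re^{\ri y})$, we get
\begin{equation}\label{L}
-\mathcal L(\ri\re^{\ri k\theta})=\hat w_0\hat w_k+\sum_{a=1}^{k-1}\hat w_a\hat w_{k-a}.
\end{equation}

In Case U take unit masses at the $\theta_r$. Then $u_i=-\mathcal L(\psi_i)$, and $\psi_i$ is the real or imaginary part of $\sqrt2\,\ri\re^{\ri k\theta}$ with $k=|i|$. We have
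$$
\sum_{|j|=a}p_j\phi_j=2\,{\rm Re}\,(\hat w_a\re^{-\ri a\theta}),\qquad
\sum_{|l|=k-a}p_l\psi_l=2\,{\rm Im}\,(\hat w_{k-a}\re^{-\ri(k-a)\theta}).
$$
The product of these two functions with $\ri\re^{\ri k\theta}$ has mean $\hat w_a\hat w_{k-a}$. Hence
$u_i=Np_i+\sum_{|j|+|l|=k}g_{ijl}\,p_jp_l$. Also $\sum_{|j|=k/2}g_{ijj}=0$.

In Case J,
$$
\rho\propto\prod_{r<s}(\cos\theta_r-\cos\theta_s)^2\prod_r\Big(\sin\frac{\theta_r}2\Big)^{2\al+1}\Big(\cos\frac{\theta_r}2\Big)^{2\bt+1}.
$$
Take unit masses at $\pm\theta_r$, mass $\al$ at $0$ and mass $\bt$ at $\pi$, so that $\hat w_0=N$ and $\hat w_k=p_k$. From $2\cot\theta=\cot\frac\theta2-\tan\frac\theta2$ we find
$\mathcal L(\psi_k)=-2u_k+\al^2\psi_k'(0)+\bt^2\psi_k'(\pi)$. Since $\psi_k=2\,{\rm Re}\,(\ri\re^{\ri k\theta})$, formula (\ref{L}) gives
$$
u_k=Np_k+\sum_{a=1}^{k-1}p_ap_{k-a}-k\big(\al^2+(-1)^k\bt^2\big).
$$
Here $g_{kjl}=1$ when $j+l=k$, and $\sum_{j+l=k}j\delta_{jl}=k(1+(-1)^k)/4$. Both cases are therefore contained in the next statement.

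\begin{theorem}\label{thloop}
For smooth $F$ we have $\E_0[V_iF]=\E_0[u_iF]$, where
$$
u_i=Np_i-|i|\kappa_i+\sum_{|j|+|l|=|i|}g_{ijl}\,\big(p_jp_l-|j|\delta_{jl}\big).
$$
\end{theorem}

The time dependence is handled by the Toda molecule equation \cite[\S2]{BCE}. It says that $(\log D_n)''=h_n/h_{n-1}$, where $h_n$ is the squared norm of the monic orthogonal polynomial $P_n$. Since $P_n$ has smaller norm than $xP_{n-1}$ and $|x|\le1$, this ratio is at most one. So the density $w_t$ of the ensemble with respect to the one at $t=0$ satisfies
\begin{equation}\label{toda}
\E_0[w_t^2]=\frac{D_n(2t)D_n(0)}{D_n(t)^2}\le\re^{t^2}.
\end{equation}

\section{Ladder operators and comparison of moments}

We now regard the $p_i$ as free variables. A real polynomial $Q$ in these variables can be evaluated on the ensemble. It can also be evaluated on independent centered Gaussian variables of variance $|i|$, and $\|Q\|_q$ will always denote its $L^q$ norm for that Gaussian measure. The lowering and raising operators
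$$
a_i=|i|\frac{\partial}{\partial p_i},\qquad a_i^*=p_i-a_i
$$
are adjoint in the Gaussian $L^2$ space, and $[a_i,a_j^*]=|i|\delta_{ij}$. The Hermite polynomials
$$
H_\nu=\prod_i\frac{(a_i^*)^{\nu_i}}{\sqrt{\nu_i!\,|i|^{\nu_i}}}\;1
$$
form an orthonormal basis, in which $a_i$ and $a_i^*$ have nonnegative matrix entries.

We say that $H_\nu$ has {\em degree} $\sum\nu_i$ and {\em level} $\sum|i|\nu_i$. The level is the eigenvalue of $\mathcal E=\sum a_i^*a_i$. Let $\cP_w$ be the span of the $H_\nu$ of level at most $w$. It is finite dimensional, and $\cP_w\cP_{w'}\subset\cP_{w+w'}$. For $Q\in\cP_w$,
\begin{equation}\label{low}
\sum_j\|a_jQ\|_2^2=\langle Q,\mathcal EQ\rangle\le w\|Q\|_2^2 .
\end{equation}

For $Q=\sum Q_\nu H_\nu$ define a second Hilbert norm by
$$
\|Q\|^2=\sum_\nu9^{\deg\nu}Q_\nu^2 .
$$
Nelson's hypercontractive inequality \cite{Nel} states that $\|Q\|_q^2\le\sum(q-1)^{\deg\nu}Q_\nu^2$ for $q\ge2$. In particular $\|Q\|_8\le\|Q\|$. From (\ref{low}) and its dual we obtain
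\begin{equation}\label{ladder}
\sum_j\|a_jQ\|^2\le w\|Q\|^2,\qquad
\Big\|\sum_ja_j^*Q_j\Big\|^2\le9w\sum_j\|Q_j\|^2,
\end{equation}
provided that $Q$ and all the $a_j^*Q_j$ lie in $\cP_w$.

By (\ref{Vp}) and the chain rule, $V_i$ acts on polynomials as $Na_i+\sum_{j,l}g_{ijl}\,(a_j^*+a_j)a_l$. Also
$$
p_jp_l-|j|\delta_{jl}=a_j^*a_l^*+a_j^*a_l+a_l^*a_j+a_ja_l .
$$
Subtract $V_i$ from the operator of multiplication by $u_i$. A pair with $|j|+|l|=|i|$ leaves $g_{ijl}(a_l^*a_j^*+a_l^*a_j)$. On the remaining pairs $g_{ijl}$ is antisymmetric by (\ref{anti}). There the terms $a_ja_l$ cancel, and $-g_{ijl}a_j^*a_l$ becomes $g_{ijl}a_l^*a_j$ after exchanging $j$ and $l$. Thus
\begin{equation}\label{key}
u_i-V_i=Na_i^*-|i|\kappa_i+\sum_{j,l}g_{ijl}\,a_l^*a_j+\sum_{|j|+|l|=|i|}g_{ijl}\,a_l^*a_j^* .
\end{equation}
Apart from $|i|\kappa_i$, every term has a raising operator on its left. The upper bounds rest on this fact.

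Its first use is to compare the ensemble with the Gaussian measure on polynomials.

\begin{theorem}\label{thcomp}
There is $\delta_0>0$ such that $\E[Q^2]\le C\|Q\|^2$ for all $Q\in\cP_{\delta_0N}$.
\end{theorem}

\begin{proof}
Put $B=\sum_i(u_i-V_i-Na_i^*)a_i$. Theorem \ref{thloop}, applied to $a_iQ$ and summed over $i$, gives
\begin{equation}\label{rec}
N\,\E_0[\mathcal EQ]=-\E_0[BQ].
\end{equation}
By (\ref{key}), $B$ maps $\cP_w$ into itself. We claim that its $L^2$ norm there is at most $Cw^2$.

Let $Q,Q'\in\cP_w$ be unit vectors in $L^2$. Among the triples with $g_{ijl}\ne0$ and all frequencies at most $w$, each pair of indices occurs at most $4$ times and each index at most $8w$ times. By Cauchy--Schwarz and (\ref{low}),
$$
\sum|g_{ijl}|\,\|a_lQ'\|_2\,\|a_ja_iQ\|_2\le(8w\cdot w)^{1/2}(4w^2)^{1/2}\le6w^2 .
$$
This bounds the terms $a_l^*a_ja_i$. The terms $a_l^*a_j^*a_i$ are bounded in the same way with $Q$ and $Q'$ exchanged. Finally $\sum_i|i|\,\|a_iQ\|_2\le(2w^3)^{1/2}w^{1/2}$. The claim follows.

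Let $Q\in\cP_w$ have Gaussian mean zero, and split it into pieces with levels in $(2^{-s-1}w,2^{-s}w]$, $s\ge0$. Summing the claim over the pieces gives $\|B\mathcal E^{-1}Q\|_2\le Cw\|Q\|_2$. Let $K$ be the norm of the linear functional $\E_0$ on $(\cP_w,\|\cdot\|_2)$, which is finite. By (\ref{rec}), $K\le1+CKw/N$. Hence $K\le2$ for $w=4\delta_0N$, if $\delta_0$ is small.

For $Q\in\cP_{\delta_0N}$ it follows that $\E_0[Q^4]\le2\|Q\|_8^4\le2\|Q\|^4$. Now use Cauchy--Schwarz and (\ref{toda}).
\end{proof}

\section{Construction of the vector fields}

We look for vector fields which act on $X$ as the coordinate derivatives do, and whose divergence is the Gaussian one.

From now on polynomials may take values in $\R^d$. Their squared norms are summed over the coordinates, so (\ref{ladder}) and Theorem \ref{thcomp} remain valid. By a {\em family} we mean a finitely supported sequence $v=(v_i)$ of such polynomials. It defines a $d$-tuple of vector fields
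$$
\cV=\sum_iv_iV_i .
$$
We give the term $H_\nu$ of $v_i$ the level $|i|+\sum_j|j|\nu_j$.

Let $\chi_{ijl}=1$ if $|j|+|l|=|i|$ or $\min(|j|,|l|)\le m$, and let $\chi_{ijl}=0$ otherwise. Define an operator on families by
\begin{equation}\label{A}
(Av)_l=\sum_{i,j}g_{ijl}\,\big(a_j+\chi_{ijl}\,a_j^*\big)v_i .
\end{equation}
All sums are finite. If $|l|\le m$ the bracket equals $p_j$, so (\ref{Vp}) gives
\begin{equation}\label{id1}
\cV p_l=|l|\,(Nv+Av)_l,\qquad |l|\le m .
\end{equation}
Next, $\chi_{ijl}$ and $a_l^*a_j^*$ are symmetric in $j$ and $l$. By (\ref{anti}), only the pairs with $|j|+|l|=|i|$ survive in $\sum_{j,l}g_{ijl}\chi_{ijl}a_l^*a_j^*$. So (\ref{key}) gives
\begin{equation}\label{id2}
\sum_i(u_i-V_i)v_i=\sum_la_l^*(Nv+Av)_l-\sum_i|i|\kappa_iv_i .
\end{equation}

Thus the single expression $Nv+Av$ controls both the action of $\cV$ on $X$ and its divergence. Let ${\bf e}_l$, $|l|\le m$, be the standard basis of $\R^d$. Let $e$ be the family of constants $e_l={\bf e}_l/\sqrt{|l|}$ for $|l|\le m$, with $e_l=0$ otherwise. We wish to solve $Nv+Av=e$ as accurately as possible.

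Write $[Q]$ for the polynomial obtained by replacing each Hermite coefficient of each coordinate of $Q$ by its absolute value. Write $\preceq$ for inequality of all these coefficients. Define
$$
\|v\|_*=\Big\|\sum_i[v_i]\Big\| .
$$
This is a norm, and it is monotone in the absolute values of the coefficients. Moreover
$$
\sum_i\|v_i\|^2\le\|v\|_*^2,\qquad \|e\|_*^2=\sum_{|l|\le m}\frac1{|l|}\le4\log2m .
$$

Split $A=A_0+A_1$. The part $A_0$ contains the terms with $a_j$, and the terms with $a_j^*$ for which $|j|+|l|=|i|$. It does not raise the level, because $|l|\le|i|+|j|$ whenever $g_{ijl}\ne0$. The terms of $A_1$ contain $a_j^*$ and have $|i|=\big||j|-|l|\big|$. They raise the level by $2\min(|j|,|l|)\le2m$.

Suppose that $v$ has level at most $w$, where $w\ge m$, and put $T=\sum_i[v_i]$. Then
$$
\sum_l[(A_0v)_l]\preceq4\sum_{|j|\le w}(a_j+a_j^*)T .
$$
There are at most $2w$ indices $j$ here. By (\ref{ladder}) the norm of the right side is at most $4(\sqrt2\,w+6w)\|T\|$.

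In $A_1$, either $|j|\le m$ or $|j|=|i|+|l|$ with $|l|\le m$. Therefore
$$
\sum_l[(A_1v)_l]\preceq4\sum_{|j|\le m}a_j^*T+2\sum_ja_j^*T_j,\qquad
T_j=\sum_{|j|-m\le|i|<|j|}[v_i].
$$
Every term on the right lies in $\cP_{2w}$. Since $0\preceq T_j\preceq T$ and $\sum_jT_j\preceq2mT$, we have $\sum_j\|T_j\|^2\le2m\|T\|^2$. By (\ref{ladder}) each of the two sums has norm at most $6\sqrt{mw}\,\|T\|$. We have shown that
\begin{equation}\label{bounds}
\|A_0v\|_*\le30\,w\,\|v\|_*,\qquad \|A_1v\|_*\le36\sqrt{mw}\,\|v\|_* .
\end{equation}
The same proof applies when each $g_{ijl}$ is replaced by $|g_{ijl}|$. For $w$ of order $N$, raising the level thus carries an extra factor $\la^{-1/2}$. To reach such a level it must be raised a number of times of order $\la$, and this produces the factorial rate.

Fix $\delta=\min(\delta_0/2,132^{-2})$, and put
$$
b=\frac1N\sum_{|l|\le m}\sqrt{|l|}\,\kappa_l\,{\bf e}_l,\qquad\kappa=\max_l|\kappa_l| .
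$$

\begin{theorem}\label{thfield}
There are families $v$ and $\ep$ of level at most $2\delta N$ such that $Nv+Av=e+\ep$,
$$
\|v\|_*\le1,\qquad\|\ep\|_*\le N\la^{-\delta\la/4},
$$
and
$$
\Big\|\sum_i|i|\kappa_iv_i-b\Big\|\le C\kappa\,\la^{-2}\sqrt{\log2m}.
$$
\end{theorem}

\begin{proof}
Since $\la$ is large, $2m\le\delta N$. Let $\Pi$ delete all terms of level greater than $\delta N$. For $1\le q\le\sqrt\la$, let $\Lambda_q$ multiply each term of level $w$ by $q^{w/2m}$.

Conjugation by $\Lambda_q$ multiplies the matrix entries of $A_0$ by at most $1$ and those of $A_1$ by at most $q$. If $y=\Pi y$, then (\ref{bounds}) gives
\begin{equation}\label{contr}
\|\Lambda_qAy\|_*\le\big(30\,\delta N+36\sqrt{\la m\,\delta N}\,\big)\|\Lambda_qy\|_*
\le\frac N2\,\|\Lambda_qy\|_* .
\end{equation}
So the series
$$
v=\frac1N\sum_{s\ge0}\Big(-\frac{\Pi A}N\Big)^se
$$
converges in the finite dimensional range of $\Pi$, and $\|\Lambda_qv\|_*\le2\|\Lambda_qe\|_*/N$. The choice $q=1$ shows that $\|v\|_*\le1$.

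We have $Nv+\Pi Av=e$, so we put $\ep=(I-\Pi)Av$. All terms of $\ep$ have level in $(\delta N,\delta N+2m]$. With $q=\sqrt\la$,
$$
\la^{\delta\la/4}\|\ep\|_*\le\|\Lambda_qAv\|_*\le\|\Lambda_qe\|_*\le\la^{1/4}\|e\|_*\le N .
$$

For the last bound let $v'=v-e/N$ and take $q=2$. By (\ref{contr}), and by (\ref{bounds}) with $w=m$,
$$
\|\Lambda_2v'\|_*\le\frac2{N^2}\|\Lambda_2Ae\|_*\le\frac{Cm}{N^2}\|e\|_* .
$$
A term of $v_i'$ of level $w$ has $|i|\le w\le2m\,2^{w/2m}$. Hence $\|\sum|i|\kappa_iv_i'\|\le2m\kappa\|\Lambda_2v'\|_*$. This is the stated estimate, because $\sum|i|\kappa_ie_i/N=b$.
\end{proof}

\section{The upper bound in total variation}

Let $\cV$ be given by Theorem \ref{thfield}. By Theorem \ref{thloop},
$$
\E_0[\cV F]=\E_0\Big[F\sum_i(u_i-V_i)v_i\Big].
$$
In Case J we apply this to $F\re^{-tp_1/2}$, noting that $w_t$ is proportional to $\re^{-tp_1/2}$. Use (\ref{id1}), (\ref{id2}) and $\sum_la_l^*e_l=X$. For the components $\cV_k$ of $\cV$ we obtain
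\begin{equation}\label{stein}
\E[\cV_kF]=\E\big[F\,(X-\mu+R)_k\big],\qquad \cV_kX_l=\delta_{kl}+Z_{kl},
\end{equation}
where $\mu=b-\frac t2{\bf e}_1$, $Z_{kl}=\sqrt{|l|}\,(\ep_l)_k$, and
$$
R=\sum_la_l^*\ep_l+\frac t2\,\ep_1-\Big(\sum_i|i|\kappa_iv_i-b\Big).
$$
The terms containing $t$ are absent in Case U.

Write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix. Put
$$
\eta=\la^{-\delta\la/4},\qquad\eta'=\kappa\,\la^{-2}\sqrt{\log2m}.
$$
Then
\begin{equation}\label{err}
\E|R|\le N^C\eta+C\eta',\qquad \E|Z|\le N^C\eta,\qquad\sum_k\E|\cV_kZ|\le N^C\eta .
\end{equation}
The first two bounds follow from Theorems \ref{thcomp} and \ref{thfield} and from (\ref{ladder}). For the third, the middle expression in (\ref{Vp}) shows that $|V_ip_l|\le CN|l|$ on the ensemble. Therefore
$$
|\cV_kZ|\le CN\sum_i|v_i|\sum_l|a_lZ| .
$$
Each sum has at most $N$ terms, and each term lies in $\cP_{\delta_0N}$. Cauchy--Schwarz and the same estimates complete the proof of (\ref{err}).

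The matrix $Z$ must now be removed, since we want to use test functions without any bound on their derivatives. Fix a smooth function $\zeta_0$ with values in $[0,1]$, equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. Put
$$
\zeta=\zeta_0(|Z|^2),\qquad Y=\zeta\,(I+Z)^{-1},
$$
with $Y=0$ where $\zeta=0$. The matrix $Y$ has operator norm at most $2$. It is a smooth function of $Z$ with Lipschitz constant at most $C\sqrt d$. Also $|Y-\zeta I|\le2|Z|$ and $1-\zeta\le C|Z|$.

For a smooth function $F$ on $\R^d$, (\ref{stein}) gives $\sum_kY_{lk}\cV_k(F(X))=\zeta\,(\partial_lF)(X)$. Apply the first part of (\ref{stein}) to $Y_{lk}F(X)$ and sum over $k$. The result is the exact identity
\begin{equation}\label{exact}
\E\big[\zeta\,(\partial_lF)(X)\big]=\E\big[F(X)\,\big(\zeta\,(X-\mu)+R'\big)_l\big],
\end{equation}
where
$$
R'_l=(YR)_l+\big((Y-\zeta I)(X-\mu)\big)_l-\sum_k\cV_kY_{lk}.
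$$
Since $|X-\mu|\le N^C$ on the ensemble, (\ref{err}) yields $\E|R'|\le N^C\eta+C\eta'$.

The last step is the usual one in Stein's method. Let $\xi$ be standard Gaussian in $\R^d$, and let $h$ be smooth with compact support and $|h|\le1$. Set
$$
\Psi(x)=\int_0^\infty\Big(\E\,h\big(\mu+\re^{-s}(x-\mu)+\sqrt{1-\re^{-2s}}\,\xi\big)-\E\,h(\mu+\xi)\Big)\,ds .
$$
Then $h-\E\,h(\mu+\xi)=(x-\mu)\cdot\nabla\Psi-\sum_l\partial_l^2\Psi$. Integration by parts in $\xi$ gives, in every dimension,
$$
|\nabla\Psi|\le\int_0^\infty\frac{\re^{-s}\,ds}{\sqrt{1-\re^{-2s}}}=\frac\pi2 .
$$
Taking $F=\partial_l\Psi$ in (\ref{exact}) and summing over $l$, we find
$$
\big|\E\,h(X)-\E\,h(\mu+\xi)\big|\le\frac\pi2\,\E|R'|+2\,\E[1-\zeta].
$$
Such functions $h$ determine the total variation distance. We have proved the following.

\begin{theorem}\label{thup}
The total variation distance between $X$ and $G+b$ is at most
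$$
N^C\la^{-\delta\la/4}+C\kappa\,\la^{-2}\sqrt{\log2m}.
$$
In Case U, and in Case J with $\al,\bt=\pm\frac12$, we have $\kappa=0$ and $b=0$.
\end{theorem}

\section{Lower bounds from the Toeplitz theory}

We first show that the eigenvalues in one arc of length about $1/m$ differ from their Gaussian model by at least $\la^{-C\la}$. Averaging over many arcs then makes this difference visible.

Consider a group case, so that $N$ is an integer. Let $f=\sum_{|k|\le m}f_k\re^{\ri k\theta}$ be real and even. The statistic $\sum_rf(\theta_r)$ is an affine function $S(X)$ of $X$. Define $\sigma_k(s)$ and a Hankel operator on $\ell^2$ by
$$
\sum_k\sigma_k(s)z^k=\exp\Big(s\sum_{k\ge1}f_k(z^k-z^{-k})\Big),\qquad
\mathsf H(s)=\big(\sigma_{N+1+j+k}(s)\big)_{j,k\ge0}.
$$
The operator $\mathsf H(s)$ is an entire function of $s$ with values in the trace class. We use the exact formula
\begin{equation}\label{BO}
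\E\,\re^{-sS(X)}=\mathcal F(s)\,\E\,\re^{-sS(G)}.
\end{equation}
In Case U it is the identity of Geronimo and Case \cite{GC} and of Borodin and Okounkov \cite{BO}, with $\mathcal F=\det(I-\mathsf H^2)$. In the other four cases it is the identity of Basor and Ehrhardt \cite[Proposition 4.1]{BE}; see also \cite[\S7]{BCE}. There $\mathcal F=\det(I-\mathsf H)$ if $\al=\frac12$, and $\mathcal F=\det(I+\mathsf H)$ if $\al=-\frac12$.

We take for $f$ the Fej\'er kernel
$$
f(\theta)=\left(\frac{\sin((M+1)\theta/2)}{(M+1)\sin(\theta/2)}\right)^2,\qquad
f_k=\frac{M+1-|k|}{(M+1)^2}\quad(|k|\le M).
$$
Thus $0\le f\le1$, and $f(\theta)\le C(1+M|\theta|)^{-2}$ on $[-\pi,\pi]$. Put $r=\lfloor N/M\rfloor+1$ and $D=rM-N$, so that $1\le D\le M$. We choose $M$ with
$$
m/2\le M\le m,\qquad D\ge M/(8\la).
$$
If $m\le8\la$, take $M=m$. Otherwise take $M=\lfloor N/\lceil\la\rceil\rfloor$. The remainder of $N$ modulo $M$ is then less than $\lceil\la\rceil\le M/2$, so $D\ge M/2$.

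\begin{theorem}\label{thone}
In each group case there is $s\in[0,1]$ with
$$
\big|\E\,\re^{-sS(X)}-\E\,\re^{-sS(G)}\big|\ge\la^{-C\la}.
$$
Moreover $\Delta(N,m)\ge\la^{-C\la}$.
\end{theorem}\begin{proof}
Since $(r-1)M\le N$, a power $z^k$ with $k>N$ first appears at order $s^r$, and only through the term $\frac1{r!}(\sum_{k\ge1}f_kz^k)^r$. Now $f_{M-u}=(u+1)/(M+1)^2$, and $\sum(u+1)y^u=(1-y)^{-2}$. Hence
$$
\sigma_{rM-u}(s)=\frac{s^r}{r!\,(M+1)^{2r}}\binom{u+2r-1}{2r-1}+O(s^{r+1}),\qquad0\le u<D .
$$
So $\mathsf H=s^r\mathsf H_0+O(s^{r+1})$. The entries of $\mathsf H_0$ are nonnegative, are nonincreasing in $j+k$, and vanish for $j+k\ge D$. Their sum is
$$
\Sigma=\frac{1}{r!\,(M+1)^{2r}}\binom{D+2r}{2r+1}
\ge\frac{D}{r!\,(2r+1)!}\Big(\frac D{M+1}\Big)^{2r}\ge D\la^{-C\la}.
$$
The first row sums to at least $\Sigma/D$, and the trace is at least half of that. By Cauchy--Schwarz, $\tr\mathsf H_0^2\ge(\Sigma/D)^2$. In every case, therefore, the first nonzero Taylor coefficient of $\mathcal F-1$ has modulus at least $\la^{-C\la}$. It follows that $\max_{|s|=1}|\mathcal F-1|\ge\la^{-C\la}$.

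The angles form a determinantal process whose kernel $K$ is a projection with $K(\theta,\theta)\le CN$. Hence
$$
\E\,\re^{2S(X)}\le\exp\int(\re^{2f(\theta)}-1)K(\theta,\theta)\,d\theta\le\re^{C\la}.
$$
The Gaussian variable $S(G)$ has variance at most $1$ and mean between $c\la$ and $C\la$. By (\ref{BO}), $|\mathcal F|\le\re^{C\la}$ for $|s|\le2$. The two constants theorem, applied in this disc slit along $[0,1]$, gives an absolute $\omega\in(0,1)$ with
$$
\max_{|s|=1}|\mathcal F-1|\le\Big(\max_{0\le s\le1}|\mathcal F-1|\Big)^{\omega}\Big(\max_{|s|=2}|\mathcal F-1|\Big)^{1-\omega}.
$$
So $|\mathcal F(s)-1|\ge\la^{-C\la}$ for some $s\in[0,1]$. As $\E\,\re^{-sS(G)}\ge\re^{-C\la}$, the first assertion follows.

For the second use the bounded test function $\min(1,\re^{-sS})$. The truncation has no effect on $X$, since $S(X)\ge0$. It changes the expectation for $G$ by at most $C\re^{-c\la^2}$.
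\end{proof}

The next result holds in Case U, and in Case J with arbitrary parameters.

\begin{theorem}\label{thsing}
There is $c_2$ such that $\Delta(N,m)\to1$ if $m\ge c_2N\log\log N/\log N$.
\end{theorem}

\begin{proof}
By monotonicity we may take the least such $m$. Then $\la\to\infty$, $\re^{C\la}=N^{o(1)}$, and $\la^{\la}\le N^{1/c_2}$ if $c_2\ge1$.

We may also assume $t=0$. Indeed, by (\ref{toda}) and Cauchy--Schwarz, events whose probability tends to zero at time $0$ have the same property at time $t$. The same holds for $G$.

Apply Theorem \ref{thone} to $U(N')$ with $N'=\lfloor N\rfloor$, and keep the resulting $M$, $f$ and $s$. Let $y_1$ be the expectation of $\re^{-s\sum f(\theta_r)}$ over $U(N')$, and put
$$
y_0=\exp\Big(-sN'f_0+\frac{s^2}2\gamma(0)\Big),\qquad\gamma(\theta)=2\sum_{k\ge1}kf_k^2\cos k\theta .
$$
Then $|y_1-y_0|\ge\la^{-C\la}\ge N^{-1/10}$ if $c_2$ is large.

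Divide $[1,2]$ into $J=\lfloor N^{1/3}\rfloor$ equal arcs $I_a$ with midpoints $\vartheta_a$. In Case U let $S_a=\sum_rf(\theta_r-\vartheta_a)$. In Case J let $S_a=\sum_r[f(\theta_r-\vartheta_a)+f(\theta_r+\vartheta_a)]$. These are affine functions of $X$, so
$$
\Phi=\frac1J\sum_{a=1}^J\re^{-sS_a}
$$
can be evaluated at $X$ and at $G$. We will show that
\begin{equation}\label{lln}
\E\,(\Phi(G)-y_0)^2\le CN^{-1/3},\qquad\E\,(\Phi(X)-y_1)^2\le CN^{-1/3}.
\end{equation}
By Chebyshev's inequality, the set $\{|\Phi-y_0|>\frac12N^{-1/10}\}$ then has probability tending to $0$ for $G$ and to $1$ for $X$.

The variables $S_a(G)$ are jointly Gaussian. In Case U they have mean $Nf_0$ and covariance $\gamma(\vartheta_a-\vartheta_{a'})$. In Case J they have mean $Nf_0-\al f(\vartheta_a)-\bt f(\pi-\vartheta_a)$ and covariance $\gamma(\vartheta_a-\vartheta_{a'})+\gamma(\vartheta_a+\vartheta_{a'})$. The sequence $kf_k^2$ has total variation $O(1/M)$, so summation by parts gives
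$$
|\gamma(\theta)|\le\frac{C}{M|\sin(\theta/2)|}.
$$
Thus the means are $N'f_0+O(1/M)$, the variances are $\gamma(0)+O(1/M)$, and the covariances for $a\ne a'$ are $O(J/M)$. Hence $\Phi(G)$ has mean $y_0+O(1/M)$ and variance $O(1/J+J/M)$. This is the first half of (\ref{lln}).

For the second half put $\tilde S_a=\sum_{\theta_r\in I_a}f(\theta_r-\vartheta_a)$. The decay of $f$ shows that, for every configuration,
\begin{equation}\label{trunc}
0\le S_a-\tilde S_a\le CNJ^2/M^2\le C\la^2N^{-1/3}.
\end{equation}
Let $\varphi_a=(1-\re^{-sf(\cdot-\vartheta_a)})1_{I_a}$, and let $K$ be the projection kernel of the angles. Then
$$
\E\,\re^{-s\tilde S_a}=\det\big(I-\sqrt{\varphi_a}\,K\sqrt{\varphi_a}\big).
$$
For $a\ne a'$, the expectation of $\re^{-s\tilde S_a-s\tilde S_{a'}}$ is the same determinant with $\varphi_a+\varphi_{a'}$ in place of $\varphi_a$. That operator is nonnegative. By Fischer's inequality its determinant is at most the product of the determinants of its two diagonal blocks. So the variables $\re^{-s\tilde S_a}\in[0,1]$ have nonpositive covariances, and their average has variance at most $1/J$.

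It remains to find their means. Let $K'$ be the kernel of $U(N')$,
$$
K'(\theta,\theta')=\frac{\sin(N'(\theta-\theta')/2)}{2\pi\sin((\theta-\theta')/2)}.
$$
In Case U, $K=K'$. In Case J, Darboux's formula \cite[Theorem 8.21.8]{Sz} says that the $k$th orthonormal Jacobi function on $[0,\pi]$ equals
$$
\sqrt{\frac2\pi}\,\cos\Big(\Big(k+\frac{\al+\bt+1}2\Big)\theta-\frac\pi2\Big(\al+\frac12\Big)\Big)+O\Big(\frac1{k+1}\Big),
$$
uniformly on $[1,2]$. Summing the products over $k<n$ gives $K-K'=O(\log N)$ on $[1,2]^2$.

At any $q$ points of $[1,2]$, a convex combination of the two kernel matrices is positive semidefinite with diagonal entries at most $N$. By Hadamard's inequality its cofactors are at most $N^{q-1}$ in modulus. The two $q\times q$ determinants therefore differ by at most $Cq^2N^{q-1}\log N$. Since $\int\varphi_a\le C/M$, the two Fredholm series differ by at most
$$
C\log N\sum_{q\ge1}\frac{q^2}{q!}\,N^{q-1}\Big(\frac CM\Big)^q\le\re^{C\la}\,\frac{\log N}N .
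$$
Now use (\ref{trunc}) for $U(N')$, together with rotation invariance. This gives $\E\,\re^{-s\tilde S_a}=y_1+O(\la^2N^{-1/3})$. With (\ref{trunc}) and the variance bound, the second half of (\ref{lln}) follows.
\end{proof}

We can now collect the results. Suppose that $m\le c_1N\log\log N/\log N$ and that $N$ is large. Then $\la\log\la\ge(\log N)/(2c_1)$. If $c_1$ is small, the first term in Theorem \ref{thup} is therefore at most $\la^{-\delta\la/8}$. In this range $\la^{-1}\sqrt{\log2m}\to0$. Finally $|b|\le C\kappa/\la$, and the total variation distance between $G$ and $G+b$ is $|b|/\sqrt{2\pi}+O(|b|^3)$. Theorems \ref{thup}, \ref{thone} and \ref{thsing} thus give our main result.

\begin{theorem}\label{thmain}
Consider Case U, or Case J with fixed $\al,\bt>-1$ and $t\in\R$. There are constants $0<c_1<c_2$ such that the following hold as $N\to\infty$, uniformly in $m$.
\begin{enumerate}
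\item If $1\le m\le c_1N\log\log N/\log N$, then $\Delta(N,m)\to0$. In this range (\ref{rate}) holds in the group cases and (\ref{gen}) holds in Case J.
\item If $m\ge c_2N\log\log N/\log N$, then $\Delta(N,m)\to1$.
\end{enumerate}
\end{theorem}

The first part can be read as a coupling. Given $q>0$, a Haar unitary matrix and independent standard complex Gaussian variables $\xi_k$ can be placed on one probability space so that, with probability at least $1-N^{-q}$, the two series
$$
-\log\det(I-zU)\qquad\text{and}\qquad\sum_{k\ge1}\frac{\xi_k}{\sqrt k}\,z^k
$$
have identical coefficients up to degree $c_qN\log\log N/\log N$. Any statement in probability about that part of the Gaussian field then holds for the matrix. By the second part, no coupling does better than this by more than a constant factor.

Our argument does not match $c_1$ with $c_2$. For $U(N)$, the leading term of $\mathcal F$ suggests that $\Delta$ behaves like $\sqrt m\,\la^{-(1+o(1))\la}$ while this quantity is small. We therefore conjecture a sharp transition at $m\sim2N\log\log N/\log N$, but we have not proved it.

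\begin{thebibliography}{99}

\bibitem{AHMP} J. Angst, R. Herry, D. Malicet and G. Poly, Sharp total variation rates of convergence for fluctuations of linear statistics of $\beta$-ensembles, preprint (2024).

\bibitem{BC} E. Basor and Y. Chen, Perturbed Hankel determinants, J. Phys. A 38 (2005), 10101--10106.

\bibitem{BCE} E. Basor, Y. Chen and T. Ehrhardt, Painlev\'e V and time-dependent Jacobi polynomials, J. Phys. A 43 (2010), 015204.

\bibitem{BE} E. Basor and T. Ehrhardt, Determinant computations for some classes of Toeplitz-Hankel matrices, Oper. Matrices 3 (2009), 167--186.

\bibitem{BO} A. Borodin and A. Okounkov, A Fredholm determinant formula for Toeplitz determinants, Integral Equations Operator Theory 37 (2000), 386--396.

\bibitem{CJ} K. Courteaut and K. Johansson, Multivariate normal approximation for traces of orthogonal and symplectic matrices, Ann. Inst. Henri Poincar\'e Probab. Stat. 60 (2024).

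\bibitem{CJL} K. Courteaut, K. Johansson and G. Lambert, From Berry--Esseen to super-exponential, Electron. J. Probab. 29 (2024).

\bibitem{DE} P. Diaconis and S. N. Evans, Linear functionals of eigenvalues of random matrices, Trans. Amer. Math. Soc. 353 (2001), 2615--2633.

\bibitem{DS} P. Diaconis and M. Shahshahani, On the eigenvalues of random matrices, J. Appl. Probab. 31A (1994), 49--62.

\bibitem{DoSt} C. D\"obler and M. Stolz, Stein's method and the multivariate CLT for traces of powers on the classical compact groups, Electron. J. Probab. 16 (2011), 2375--2405.

\bibitem{Ful} J. Fulman, Stein's method, heat kernel, and traces of powers of elements of compact Lie groups, Electron. J. Probab. 17 (2012).

\bibitem{GC} J. S. Geronimo and K. M. Case, Scattering theory and polynomials orthogonal on the unit circle, J. Math. Phys. 20 (1979), 299--310.

\bibitem{JS} A. Jevicki and B. Sakita, The quantum collective field method and its application to the planar limit, Nuclear Phys. B 165 (1980), 511--527.

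\bibitem{Joh97} K. Johansson, On random matrices from the compact classical groups, Ann. of Math. 145 (1997), 519--545.

\bibitem{Joh98} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998), 151--204.

\bibitem{JL} K. Johansson and G. Lambert, Multivariate normal approximation for traces of random unitary matrices, Ann. Probab. 49 (2021), 2961--3010.

\bibitem{LLW} G. Lambert, M. Ledoux and C. Webb, Quantitative normal approximation of linear statistics of $\beta$-ensembles, Ann. Probab. 47 (2019), 2619--2685.

\bibitem{Nel} E. Nelson, The free Markoff field, J. Funct. Anal. 12 (1973), 211--227.

\bibitem{Stein} C. Stein, The accuracy of the normal approximation to the distribution of the traces of powers of random orthogonal matrices, Technical Report 470, Stanford University (1995).

\bibitem{Sz} G. Szeg\H o, {\em Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., Providence, 1975.

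\end{thebibliography}
\end{document}
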